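# Exponential mixing for the Navier–Stokes equations on the sphere driven by a degenerate Poisson noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Navier–Stokes equations on the two-dimensional sphere, kicked at the times of a Poisson process, have a unique invariant measure and mix exponentially in the dual-Lipschitz metric. The viscosity and the jump rate are arbitrary. The hypotheses are a moment bound, a saturation condition on the support of the jump law, and an accessibility condition which is automatic when there is no deterministic force. The jump law need not have a density: three fixed kicks suffice for every viscosity. The proof uses only the randomness of the jump times. Its main step shows that, in a stationary regime, a jump never enlarges the space of directions reachable by the linearised equation. This yields Hörmander brackets even though the derivative with respect to the noise always has finite rank.

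**Key words:** Navier–Stokes equations, Poisson noise, exponential mixing, coupling, controllability, Hörmander condition

**MSC2020:** 60H15, 37A25, 35Q30, 93B05

## 1 Introduction

We study a viscous fluid on the unit sphere $S^2\subset\mathbf R^3$, stirred by kicks that arrive at random times. Its vorticity solves
$$
dw_t=f(w_t)\,dt+dY_t,\qquad f(w)=-\nu Aw-\tfrac12B(w,w)+h. \tag{1.1}
$$
The phase space $H$ consists of the real square-integrable functions with zero mean, and $H^s$, $H^\infty$ are the corresponding Sobolev and smooth spaces. Here $\nu>0$, $h\in H^\infty$, $A=-\Delta$, and, for $z\in S^2$,
$$
u(a)=z\times\nabla\Delta^{-1}a,\qquad B(a,b)=u(a)\cdot\nabla b+u(b)\cdot\nabla a .
$$
The noise is the compound Poisson process
$$
Y_t=\sum_{k\ge1}\eta_k\mathbf 1_{[\tau_k,\infty)}(t).
$$
The times $\tau_k$ form a Poisson process of rate $\lambda>0$. The kicks $\eta_k$ are independent of these times and of each other, with common law $\ell$ on $H^\infty$. The case we have in mind is that of a law carried by a finite-dimensional space, or even a finite set, which does not depend on $\nu$.

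Let $P_t(x,\cdot)$ be the transition function and $\mathfrak P_t,\mathfrak P_t^*$ the Markov semigroups. We make three hypotheses.

**(C1)** For all $a,s>0$, we have $\int e^{a\|\eta\|_s}\,\ell(d\eta)<\infty$.

**(C2)** The law $\ell$ is *saturating*: the smallest vector space $E_\infty$ which contains $\operatorname{supp}\ell$ and is stable under $B$ is dense in $H^2$.

**(C3)** Some point $\hat x\in H$ is *accessible*: for all $\epsilon,R>0$ there is $T>0$ such that
$$
\inf_{\|x\|\le R}P_T\big(x,\{y:\|y-\hat x\|<\epsilon\}\big)>0 .
$$

Condition (C2) is a bracket condition of the kind used by Agrachev and Sarychev [AS08]. It involves neither $\nu$ nor $\lambda$. When $h=0$, Condition (C3) holds with $\hat x=0$, because long intervals without jumps have positive probability.

**Main Theorem.** *Let $\nu,\lambda>0$ be arbitrary and suppose that (C1)–(C3) hold. Then (1.1) has exactly one invariant measure $\mu^{\rm inv}$, and there are $C,c>0$ such that*
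$$
\|\mathfrak P_t^*\mu-\mu^{\rm inv}\|_L^*\le Ce^{-ct}\Big(1+\int_H\|x\|\,\mu(dx)\Big) \tag{1.2}
$$
*for every probability measure $\mu$ on $H$ and every $t\ge0$.*

In Section 5, we check (C2) for a law carried by three explicit spherical polynomials.

For white noise acting on a few modes, ergodicity at every viscosity is due to Hairer and Mattingly [HM06, HM08], who treat the sphere in [HM11]. Kuksin, Nersesyan and Shirikyan [KNS20] obtained mixing for bounded observable noises. Peng, Zhai and Zhang [PZZ24] proved uniqueness for subordinated Brownian motions with infinitely many jumps in every interval, and Liu, Xiang and Zhang [LXZ26] recently considered a spatially localised noise. All these noises have infinitely many parameters in a bounded time interval.

The classical results on compound Poisson noise require all determining modes to be forced [Ne08, KS12]. Kuksin and Zhang [KZ20] point out that attempts to extend [HM06] to such noises had failed. Nersesyan and Raquépas [NR21] proved mixing under degenerate Poisson noise in finite dimension, for jump laws with a positive density, and applied it to Galerkin approximations of PDEs. The Main Theorem requires neither a truncation nor a density. In exchange, it needs lighter tails than [NR21], and total variation is replaced by the dual-Lipschitz metric. We know of no earlier result in which a fixed finite set of kicks mixes a Navier–Stokes flow at every viscosity.

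The difficulty is that only finitely many jumps occur in finite time. The derivative of the solution with respect to the noise therefore has finite rank, and its range is never dense. A rare burst of jumps controls many modes, but an uncontrolled direction could move to higher frequencies during the burst and come back afterwards.

We get around this by studying the closed space $R_t$ of directions reachable, to first order, by shifting the jump times of the whole past. On long time intervals, the linearised flow preserves a cone around the spherical harmonics of degree at most $N$. The largest dimension of a subspace of $R_t$ lying in this cone never decreases, and is at most $(N+1)^2$. Over a time $N^3$, it is thus constant at most jumps. By stationarity, *no* jump enlarges $R_t$. Since $R_t$ does not anticipate the jumps, a vector available at the jump times is then available at almost all times. We can now differentiate in time and generate all the brackets.

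The cones are constructed in Appendix A, using the fact that the geodesics of the sphere are closed. This is the only step that depends essentially on the geometry. It does not apply to the torus, and we do not settle that case.

Several ingredients have precedents. Differentiation with respect to jump times goes back to [CP90], and bracket conditions for finite-dimensional piecewise deterministic processes appear in [BH12]. Deriving contraction from compactness and a dense range is the idea of [HM06, KNS20]; see also [LLL26]. Our last step is the weak Harris argument of [HMS11]. The cones combine the cone method of [MS88], a change of variables in the spirit of the one-dimensional construction of [KZ18], and Weinstein's averaging [We77].

### Notation

- $\|\cdot\|$ is the $L^2$ norm or an operator norm, and $\|\cdot\|_s$ is the $H^s$ norm.
- $\mathcal H_n$ is the space of spherical harmonics of degree $n$. We write $\mathsf P_N$ for the projection onto degrees at most $N$, and $\mathsf Q_N=I-\mathsf P_N$.
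- $\|\mu\|_L^*=\sup\{|\langle g,\mu\rangle|:\|g\|_\infty+\operatorname{Lip}g\le1\}$.
- $U(x)=e^{\|x\|}$.
- For vector fields, $[g_1,g_2]=Dg_2\,g_1-Dg_1\,g_2$.

## 2 Preliminaries and existence of an invariant measure

We use the standard well-posedness and regularity theory of the deterministic equation [Il91, KS12]. For each $x\in H$ and each realisation of the noise, (1.1) has a unique càdlàg solution, which takes values in $H^\infty$ for $t>0$. Let $J_{s,t}$ be the solution operator of
$$
\partial_tv+\nu Av+B(w_t,v)=0. \tag{2.1}
$$
It is compact on $H$ for $s<t$.

Given $k$ jumps in $(0,T)$, write $w_T=S(x,\boldsymbol\tau,\boldsymbol\eta)$, where $\boldsymbol\tau$ ranges over an open simplex in $\mathbf R^k$. The map $S$ is differentiable in $(x,\boldsymbol\tau)$, its derivatives are jointly continuous in all variables, and
$$
D_xS=J_{0,T},\qquad \partial_{\tau_j}S=J_{\tau_j,T}X_j,\qquad X_j:=f(w_{\tau_j-})-f(w_{\tau_j}). \tag{2.2}
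$$

Let $r$ be the integer in Proposition 2.3 below. Set $s_0=r+3$, $|\eta|=\|\eta\|_{s_0}$, and
$$
\Xi_{s,t}=\sum_{s<\tau_j\le t}|\eta_j|,\qquad \rho_t=1+\|w_{t-1}\|+\Xi_{t-1,t}.
$$
The following pathwise estimates are proved in Appendix B.

**Lemma 2.1.** *There are constants $C,p$ such that:*

*(i)* $\|w_t\|\le e^{-2\nu(t-s)}\|w_s\|+C+\sum_{s<\tau_j\le t}e^{-2\nu(t-\tau_j)}|\eta_j|$ *for $s\le t$;*

*(ii)* $\|u(w_t)\|_{L^\infty}\le C\rho_t$ *and* $\|w_t\|_{s_0}\le C\rho_t^p$;

*(iii)* $\|J_{t-1,t}\|\le e^{C\rho_t}$, *and* $\|w_t-w_t'\|\le e^{C\rho_t}\|w_{t-1}-w'_{t-1}\|$ *for any solution $w'$ with the same noise.*

By (i), (C1) and Campbell's formula,
$$
\mathbb E_xe^{a\|w_t\|}\le C_a\exp\big(ae^{-2\nu t}\|x\|\big)\qquad(a>0,\ t\ge0). \tag{2.3}
$$
By (i) and (iii), solutions starting from $x$ and $y$ with the same noise satisfy, for integer $n$,
$$
\|w_n-w_n'\|\le L_n\|x-y\|,\qquad L_n:=\exp\big(C(n+\|x\|+\Xi_{0,n})\big). \tag{2.4}
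$$

**Lemma 2.2.** *There is an invariant measure. Moreover, any probability measure $\mu$ with $\mathfrak P_1^*\mu=\mu$ satisfies $\langle U^a,\mu\rangle\le C_a$ for all $a>0$.*

*Proof.* The semigroup is Feller. By (2.3) and Lemma 2.1(ii), the laws of $w_t$, $t\ge1$, are tight, uniformly for $x$ in a ball. The Bogolyubov–Krylov argument gives existence. For the moment bound, apply (2.3) to $\langle U^a\wedge K,\mu\rangle=\langle\mathfrak P_n(U^a\wedge K),\mu\rangle$, and let $n\to\infty$ and then $K\to\infty$. ∎

We now state the deterministic tool proved in Appendix A. On a bounded interval $I$, consider
$$
\partial_tv+\nu Av+u(t)\cdot\nabla v+W(t)v=0. \tag{2.5}
$$
Here $u(t)$ is a smooth divergence-free vector field and $W(t)$ is a bounded operator on $L^2(S^2)$, both piecewise continuous in $t$.

**Proposition 2.3.** *There are $r\in\mathbf N$ and $C_0\ge1$, depending only on $\nu$, with the following property. Suppose that $\|u\|_{L^\infty}\le m$ and $1+\|u\|_{C^r}+\|W\|\le M$ on $I$. Let $N$ be an integer such that*
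$$
\delta:=C_0Me^{C_0m}N^{-1/12}\le\tfrac12 .
$$
*Then there is a continuous family of invertible operators $G(t)$, equal to the identity on the range of $\mathsf P_{N/2}$ and satisfying $\|G(t)^{\pm1}\|\le e^{C_0m}$, such that the cones*
$$
\mathcal C_a(t)=\{v:\|\mathsf Q_NG(t)v\|\le a\|\mathsf P_NG(t)v\|\}
$$
*are invariant in the following sense. If a solution of (2.5) has $0\ne v(s)\in\mathcal C_1(s)$, then $0\ne v(t)\in\mathcal C_1(t)$ for $t\ge s$, and $v(t)\in\mathcal C_\delta(t)$ for $t\ge s+1$.*

Equation (2.1) has the form (2.5), with $u(t)=u(w_t)$ and $W(t)v=u(v)\cdot\nabla w_t$, extended by zero on constants. In this case $\|u(t)\|_{C^r}+\|W(t)\|\le C\|w_t\|_{s_0}$.

## 3 Controllability of the linearised equation

Define the reachable spaces
$$
R_{s,t}=\operatorname{span}\{J_{\tau_j,t}X_j:s<\tau_j\le t\},
$$
and let $\Pi^\perp_{s,t}$ be the orthogonal projection onto $R_{s,t}^\perp$. By (2.2), $R_{0,T}$ is the range of $D_{\boldsymbol\tau}S$.

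In Sections 3.1 and 3.2, we fix a probability measure $\mu$ with $\mathfrak P_1^*\mu=\mu$. We work with the corresponding solution $(w_t)_{t\in\mathbf R}$. Jointly with the noise, it is stationary under integer shifts, and at each time the future noise is independent of the past. Put
$$
R_t=\overline{\operatorname{span}}\{J_{\tau_j,t}X_j:\tau_j\le t\},\qquad R_{t-}=\overline{\operatorname{span}}\{J_{\tau_j,t}X_j:\tau_j<t\}.
$$
Then $J_{s,t}R_s\subset R_{t-}\subset R_t$ for $s<t$.

### 3.1 Jumps do not enlarge the reachable space

The next proposition is the main step of the paper.

**Proposition 3.1.** *Let $\gamma:H^\infty\times H^\infty\to H^\infty$ be continuous. Suppose that, almost surely, each vector $\gamma_j:=\gamma(w_{\tau_j-},\eta_j)$ is the limit in $H^1$ of vectors $g_n\in R_{t_n}$ with $t_n\to\tau_j$. Then, for every $\eta\in\operatorname{supp}\ell$, almost surely,*
$$
\gamma(w_t,\eta)\in R_t\quad\text{for a.e. }t.
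$$

*Proof.* We first show that $\gamma_j\in R_{\tau_j-}$, and then pass from the jump times to almost all times.

*Step 1: Cones on a long interval.* Let $I=[0,N^3+1]$. For a small $\epsilon_0>0$, let $\Omega_N$ be the event that $\rho_k\le\epsilon_0\log N$ for all integers $k\in I$. The $\rho_k$ are identically distributed and have all exponential moments, so $\mathbb P(\Omega_N)\to1$.

For $t\in[k,k+1]$, we have $\rho_t\le C(\rho_k+\rho_{k+1})$. Fix $\epsilon_0$ small enough. By Lemma 2.1(ii), on $\Omega_N$ and for large $N$, Proposition 2.3 applies on $I$ with deterministic parameters satisfying $e^{C_0m}\le N^{1/100}$ and $M\le C(\log N)^p$. In particular,
$$
\epsilon_N:=3e^{2C_0m}(\delta+2/N)\to0 .
$$

*Step 2: A monotone index.* On $\Omega_N$, let $i(t)$ be the largest dimension of a subspace of $R_t$ contained in $\mathcal C_1(t)$. The map $\mathsf P_NG(t)$ is injective on such a subspace, so $i(t)\le(N+1)^2$. By Proposition 2.3, $i$ is non-decreasing. Hence
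$$
i(k-1)=i(k+1) \tag{3.1}
$$
for all but at most $2(N+1)^2$ of the integers $k\in[1,N^3]$.

*Step 3: Approximation when the index is constant.* Suppose that (3.1) holds. Choose a subspace $F\subset R_{k-1}\cap\mathcal C_1(k-1)$ of dimension $i(k-1)$, and put $F_t=J_{k-1,t}F$. For $t\in[k,k+1]$, the space $F_t$ has dimension $i(t)$, depends continuously on $t$, and lies in $R_{t-}\cap\mathcal C_\delta(t)$. We claim that
$$
\operatorname{dist}(g,F_t)\le\epsilon_N\|g\|_1\qquad\text{for all }g\in R_t\cap H^1. \tag{3.2}
$$

Write $\mathsf p=\mathsf P_NG(t)$ and $\mathsf q=\mathsf Q_NG(t)$. Choose $l\in F_t$ so that $\mathsf pl$ is the orthogonal projection of $\mathsf pg$ onto $\mathsf pF_t$, and set $y=g-l$.

Suppose that $\|\mathsf qy\|<\frac12\|\mathsf py\|$. Then $y\notin F_t$, and for $l'\in F_t$ and $a\in\mathbf R$, orthogonality gives
$$
\|\mathsf q(l'+ay)\|\le\tfrac12\|\mathsf pl'\|+\tfrac12|a|\,\|\mathsf py\|\le\|\mathsf p(l'+ay)\|.
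$$
This contradicts the maximality of $\dim F_t$. Therefore $\|\mathsf py\|\le2\|\mathsf qy\|$, and
$$
\|G(t)y\|\le3\|\mathsf qy\|\le3\big(\|\mathsf qg\|+\delta\|\mathsf pg\|\big).
$$
Finally, $\mathsf qg=\mathsf q\mathsf Q_{N/2}g$, so $\|\mathsf qg\|\le2e^{C_0m}\|g\|_1/N$. This proves (3.2).

If $\tau_j\in(k,k+1)$, apply (3.2) to $g_n\in R_{t_n}$ and let $n\to\infty$. Since $F_{\tau_j}\subset R_{\tau_j-}$, we obtain
$$
\operatorname{dist}(\gamma_j,R_{\tau_j-})\le\epsilon_N\|\gamma_j\|_1 .
$$

*Step 4: Stationarity.* Fix $\epsilon>0$. Let $\mathcal B_k$ be the event that $\operatorname{dist}(\gamma_j,R_{\tau_j-})>\epsilon\|\gamma_j\|_1$ for some $\tau_j\in(k,k+1)$. Its probability does not depend on $k$. Once $\epsilon_N\le\epsilon$, Steps 2 and 3 give
$$
N^3\,\mathbb P(\mathcal B_0)=\mathbb E\sum_{k=1}^{N^3}\mathbf 1_{\mathcal B_k}\le2(N+1)^2+N^3\,\mathbb P(\Omega_N^c).
$$
Thus $\mathbb P(\mathcal B_0)=0$. As $\epsilon$ is arbitrary, $\gamma_j\in R_{\tau_j-}$ for all $j$, almost surely.

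*Step 5: From jump times to almost all times.* The random field
$$
\Phi(t,\eta)=\operatorname{dist}\big(\gamma(w_{t-},\eta),R_{t-}\big)
$$
is predictable. Indeed, it is the infimum of the distances to countably many rational combinations of the predictable vectors $\mathbf 1_{\{\tau_j<t\}}J_{\tau_j,t}X_j$. The compensation formula for Poisson random measures gives
$$
0=\mathbb E\sum_j\Phi(\tau_j,\eta_j)=\lambda\,\mathbb E\iint\Phi(t,\eta)\,\ell(d\eta)\,dt .
$$
Since $\Phi$ is continuous in $\eta$, the conclusion follows. ∎

### 3.2 Lie brackets

**Proposition 3.2.** *Under (C1) and (C2), almost surely, $R_t=H$ for almost every $t$.*

*Proof.* Let $\mathfrak g$ be the vector space of continuous polynomial vector fields $g$ on $H^\infty$ such that, almost surely, $g(w_t)\in R_t$ for almost every $t$. We identify $a\in H^\infty$ with a constant field and write $\partial_ag=[a,g]$.

*Step 1: Brackets with the drift.* Let $g\in\mathfrak g$, and let $t$ not be a jump time. For $s<t$ close to $t$,
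$$
\frac d{ds}J_{s,t}g(w_s)=J_{s,t}[f,g](w_s).
$$
For almost every such $s$, the vector $J_{s,t}g(w_s)$ lies in the closed space $R_t$. Letting $s\uparrow t$ in the difference quotients gives $[f,g](w_t)\in R_t$. Hence $[f,\mathfrak g]\subset\mathfrak g$.

*Step 2: Brackets with the kicks.* Write $D_\eta g=g(\cdot+\eta)-g$. Proposition 3.1 applies to $\gamma(w,\eta)=f(w)-f(w+\eta)$, because $\gamma_j=X_j\in R_{\tau_j}$.

It also applies to $\gamma(w,\eta)=g(w+\eta)$ for any $g\in\mathfrak g$. In that case $\gamma_j=g(w_{\tau_j})$ is the limit of vectors $g(w_{t_n})\in R_{t_n}$, for suitable times $t_n\downarrow\tau_j$.

Thus $D_\eta f\in\mathfrak g$ and $D_\eta\mathfrak g\subset\mathfrak g$ for $\eta\in\operatorname{supp}\ell$. On polynomials,
$$
\partial_\eta=\sum_{k\ge1}\frac{(-1)^{k-1}}kD_\eta^k,
$$
and the sum is finite. Therefore $\operatorname{supp}\ell$ is contained in the vector space
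$$
\mathcal A=\{a\in H^\infty:\ \partial_af\in\mathfrak g,\ \partial_a\mathfrak g\subset\mathfrak g\}.
$$

*Step 3: Saturation.* Let $a,b\in\mathcal A$. The constant field $c=B(a,b)=-[a,[b,f]]$ belongs to $\mathfrak g$. By Step 1, so does $\partial_cf=-[f,c]$. Brackets with $a$, $b$ and $f$ preserve $\mathfrak g$, so the Jacobi identity gives $\partial_c\mathfrak g\subset\mathfrak g$. Hence $c\in\mathcal A$, and $E_\infty\subset\mathcal A$.

Choose a sequence $a_i\in E_\infty$ that is dense in $H^2$. Almost surely, for almost every $t$, the space $R_t$ contains all the vectors
$$
B(a_i,a_j)\qquad\text{and}\qquad-\partial_{a_j}f(w_t)=\nu Aa_j+B(w_t,a_j).
$$
Approximating $w_t$ by the $a_i$ gives $B(w_t,a_j)\in R_t$. Hence $Aa_j\in R_t$ for all $j$, and these vectors are dense in $H$. ∎

### 3.3 An estimate uniform in the initial condition

We return to solutions starting at time $0$. The part of the derivative that cannot be compensated by shifting jump times is measured by
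$$
Z_T:=\|\Pi_{0,T}^\perp J_{0,T}\|=\inf_\Gamma\|D_xS+D_{\boldsymbol\tau}S\,\Gamma\|. \tag{3.3}
$$
The infimum is over bounded linear maps $\Gamma:H\to\mathbf R^k$, where $k$ is the number of jumps.

**Proposition 3.3.** *For every $R>0$, as the integer $T$ tends to infinity,*
$$
\sup_{\|x\|\le R}\mathbb E_x\big[Z_T^{1/T}U(w_T)\big]\to0 .
$$

*Proof.* Put $\zeta_k=\|\Pi_{0,k}^\perp J_{k-1,k}\|$. We first show that
$$
\sup_{\|x\|\le R}\frac1T\sum_{k=1}^T\mathbb E_x(\zeta_k\wedge1)\to0. \tag{3.4}
$$
As in (3.3), $\zeta_n$ is an infimum of continuous functions of $x$. So $\varphi_n(x)=\mathbb E_x(\zeta_n\wedge1)$ is upper semicontinuous. Since $R_{k-n,k}\subset R_{0,k}$, the Markov property gives
$$
\mathbb E_x(\zeta_k\wedge1)\le\mathbb E_x\varphi_n(w_{k-n})\qquad(k\ge n).
$$

Take any $T_i\to\infty$ and $\|x_i\|\le R$. Along a subsequence, the measures $T_i^{-1}\sum_{k=1}^{T_i}P_k(x_i,\cdot)$ converge to some $\mu$ with $\mathfrak P_1^*\mu=\mu$. For every $n$, the upper limit of the corresponding averages in (3.4) is at most
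$$
\langle\varphi_n,\mu\rangle=\mathbb E\big(\|\Pi_{-n,0}^\perp J_{-1,0}\|\wedge1\big),
$$
computed for the stationary solution associated with $\mu$.

By Proposition 3.2, almost surely $R_t=H$ for some $t\in(-1,0)$. Hence the range of $J_{-1,0}$ lies in $R_0$. As $J_{-1,0}$ is compact, $\|\Pi^\perp_{-n,0}J_{-1,0}\|\to0$ when $n\to\infty$. This proves (3.4).

Next, $J_{k-1,k}R_{0,k-1}\subset R_{0,k}$, so $Z_T\le\zeta_1\cdots\zeta_T$. Therefore $Z_T^{1/T}\le T^{-1}\sum_k\zeta_k$. By Lemma 2.1(iii) and (2.3), all moments of $\zeta_k$ and $U(w_T)$ are bounded uniformly in $k$, $T$ and $\|x\|\le R$. Using $\zeta_k\le(\zeta_k\wedge1)(1+\zeta_k)$ and the Cauchy–Schwarz inequality, we get
$$
\mathbb E_x[\zeta_kU(w_T)]\le C_R\big(\mathbb E_x(\zeta_k\wedge1)\big)^{1/2}.
$$
The proposition follows from (3.4) and Jensen's inequality. ∎

## 4 Coupling argument and exponential mixing

For an integer $T\ge2$ and $\beta\in(0,1]$, both to be chosen, set $\theta=1/T$ and
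$$
d_0(x,y)=\big(\|x-y\|/\beta\big)^\theta,\qquad d(x,y)=1\wedge\Big(d_0(x,y)\,\big(U(x)\wedge U(y)\big)\Big).
$$
Let $\mathcal W_t(x,y)$ be the infimum of $\mathbb Ed$ over all couplings of $P_t(x,\cdot)$ and $P_t(y,\cdot)$. Optimal couplings can be chosen measurably [Vi09, Cor. 5.22], so they can be concatenated.

We first record what the coupling with identical noise gives. By convexity, for $n\le T+1$,
$$
\mathbb Ee^{a\Xi_{0,n}/T}=\exp\big(\lambda n(\mathbb Ee^{a|\eta_1|/T}-1)\big)\le\exp\big(2\lambda(\mathbb Ee^{a|\eta_1|}-1)\big).
$$
Together with (2.3) and (2.4), this shows that for all large $T$ and $n\in\{T,T+1\}$,
$$
\mathcal W_n(x,y)\le d_0(x,y)\,\mathbb E_x\big[L_n^\theta U(w_n)\big]\le C_1e^{\|x\|/2}d_0(x,y). \tag{4.1}
$$
The constant $C_1$ depends on neither $T$ nor $\beta$.

### 4.1 Coupling of the jump times

**Lemma 4.1.** *Let $\mathcal K\subset H$ be compact, and suppose that $\mathbb E_x[Z_T^\theta U(w_T)]<\epsilon$ for all $x\in\mathcal K$. Then there is $r_0>0$, independent of $\beta$, such that*
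$$
\mathcal W_T(x,y)\le\epsilon\,d_0(x,y)\qquad\text{for }x\in\mathcal K,\ \|x-y\|\le r_0 .
$$

*Proof.* By compactness, it suffices to treat $x$ and $y$ near a given $x_0\in\mathcal K$. Given the number $k$ of jumps, $\boldsymbol\tau$ is uniform on the simplex and independent of $\boldsymbol\eta$. Fix $\sigma>0$.

*Step 1: A finite family of controls.* Choose a set $\mathcal D$ of noise configurations such that
$$
\mathbb E_x\big[\mathbf 1_{\mathcal D^c}L_T^\theta U(w_T)\big]<\sigma\qquad\text{whenever }\|x-x_0\|\le1 .
$$
We can take for $\mathcal D$ a finite disjoint union of products of a half-open cube, whose closure lies in the open simplex, with a compact set of kicks. The functions
$$
\phi_\Gamma=\|D_xS+D_{\boldsymbol\tau}S\,\Gamma\|^\theta\,U(S)
$$
are continuous in $(x,\boldsymbol\tau,\boldsymbol\eta)$.

Divide $\mathcal D$ into finitely many small cells $c$, each the product of a cube and a Borel set of kicks. As the mesh tends to zero, the step function equal to $\inf_\Gamma\sup_c\phi_\Gamma(x_0,\cdot)$ on $c$ converges boundedly to $Z_T^\theta U(w_T)$, by (3.3). We can thus fix a partition and maps $\Gamma_c$ such that the numbers $b_c=\sup_c\phi_{\Gamma_c}(x_0,\cdot)$ satisfy
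$$
\sum_c\mathbb P(c)\,b_c\le\mathbb E_{x_0}\big[Z_T^\theta U(w_T)\big]+\sigma .
$$

*Step 2: The coupling.* Drive the solution from $x$ by $(\boldsymbol\tau,\boldsymbol\eta)$ and the solution from $y$ by $(\boldsymbol\tau',\boldsymbol\eta)$. Outside $\mathcal D$, put $\boldsymbol\tau'=\boldsymbol\tau$. On a cell $c$, put
$$
\boldsymbol\tau'=\boldsymbol\tau+\Gamma_c(y-x),
$$
with addition modulo the cube, viewed as a torus. This transformation preserves the law of the noise.

Outside an event of probability at most $C\|x-y\|$, no reduction modulo the cube takes place. In that case the mean value inequality gives, for $x,y$ close enough to $x_0$,
$$
\|S(y,\boldsymbol\tau',\boldsymbol\eta)-S(x,\boldsymbol\tau,\boldsymbol\eta)\|^\theta\,U(w_T)\le(b_c+\sigma)\|x-y\|^\theta .
$$
Consequently,
$$
\mathcal W_T(x,y)\le\Big(\mathbb E_{x_0}\big[Z_T^\theta U(w_T)\big]+3\sigma+C\|x-y\|^{1-\theta}\Big)d_0(x,y).
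$$
Choose $\sigma$ small, and then the neighbourhood of $x_0$. ∎

**Proposition 4.2.** *There are $T$ and $\beta$ such that $\mathcal W_{T+1}(x,y)\le\frac12d(x,y)$ whenever $d(x,y)<1$.*

*Proof.* We may assume $\|x\|\le\|y\|$. Then $d(x,y)=d_0(x,y)U(x)$ and $\|x-y\|<\beta$. Fix $R$ with $C_1e^{-R/2}\le\frac12$. If $\|x\|\ge R$, the claim follows from (4.1).

Let $\|x\|\le R$. Both $L_1$ and $U(w_1)$ are bounded by a variable of the form $\bar L=\exp(C(1+R+\Xi_{0,1}))$. We choose the parameters in the following order.

1. Choose $K$ and $\epsilon$ such that $C_1\mathbb E[\bar L^2\mathbf 1_{\{\Xi_{0,1}>K\}}]\le\frac14$ and $\epsilon\,\mathbb E\bar L\le\frac14$.
2. By Lemma 2.1(ii), choose a compact set $\mathcal K$ containing $w_1$ whenever $\|x\|\le R$ and $\Xi_{0,1}\le K$.
3. By Proposition 3.3, choose $T$ so large that (4.1) and the hypothesis of Lemma 4.1 hold. This determines $r_0$.
4. Choose $\beta$ such that $\beta e^{C(1+R+K)}\le r_0$.

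Use identical noise on $[0,1]$. Afterwards, use Lemma 4.1 if $\Xi_{0,1}\le K$, and (4.1) otherwise. This gives
$$
\mathcal W_{T+1}(x,y)\le d_0(x,y)\,\mathbb E\big[\bar L\big(\epsilon+C_1\bar L\,\mathbf 1_{\{\Xi_{0,1}>K\}}\big)\big]\le\tfrac12d(x,y).\qquad∎
$$

### 4.2 Concluding the proof of the Main Theorem

We follow the argument of [HMS11, Thm. 4.8]. Since $d\le1$, Proposition 4.2 remains true for every positive multiple of $T+1$. By (2.3), there is $K_1$ such that $\mathfrak P_tU\le\frac14U+K_1$ for all large $t$. Write $\Sigma=U(x)+U(y)$.

Choose a ball around $\hat x$ on which $d\le\frac12$. By (2.3), solutions from $\{U\le8K_1\}$ lie in a fixed bounded set with probability at least $\frac12$ at each time. So (C3) shows that, at any large time, they lie in the chosen ball with probability bounded below. Using independent noises, we find a multiple $t_*$ of $T+1$ and $p_*>0$ such that
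$$
\mathcal W_{t_*}(x,y)\le1-p_*\qquad\text{if }\Sigma\le8K_1 .
$$

Let $\tilde d=\sqrt{d\,(1+b\Sigma)}$, with $b>0$ small. By the Cauchy–Schwarz inequality, an optimal coupling at time $t_*$ satisfies
$$
(\mathbb E\tilde d)^2\le\mathcal W_{t_*}(x,y)\,\big(1+\tfrac14b\Sigma+2bK_1\big).
$$
The ratio of the right-hand side to $\tilde d(x,y)^2$ is at most:

- $\frac12(1+2bK_1)$ if $d(x,y)<1$;
- $(1-p_*)(1+2bK_1)$ if $d(x,y)=1$ and $\Sigma\le8K_1$;
- $(1+4bK_1)/(1+8bK_1)$ if $d(x,y)=1$ and $\Sigma>8K_1$.

For small $b$, all three numbers are less than $1$. Moreover, $\tilde d\ge1\wedge\|x-y\|$. Let $\mu^{\rm inv}$ be given by Lemma 2.2. By iteration, there is $c\in(0,2\nu]$ such that
$$
\|P_{s+nt_*}(x,\cdot)-\mu^{\rm inv}\|_L^*\le Ce^{-cnt_*}\big(1+\mathfrak P_sU(x)\big)^{1/2}.
$$
By (2.3), $\mathfrak P_sU(x)\le C$ as soon as $s\ge s_x:=(2\nu)^{-1}\log(1+\|x\|)$. Hence, for all $t\ge0$,
$$
\|P_t(x,\cdot)-\mu^{\rm inv}\|_L^*\le Ce^{-c(t-s_x)}\le Ce^{-ct}(1+\|x\|).
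$$
Convergence from every point implies uniqueness of the invariant measure. Integration against $\mu$ gives (1.2). ∎

## 5 Applications

Write $\{a,b\}=z\cdot(\nabla a\times\nabla b)$. For $a\in\mathcal H_k$ and $b\in\mathcal H_n$,
$$
B(a,b)=\Big(\frac1{n(n+1)}-\frac1{k(k+1)}\Big)\{a,b\}. \tag{5.1}
$$
Up to sign, $\{z_i,\cdot\}$ is the generator of rotations about the $i$-th axis.

**Theorem 5.1.** *Let $b_2\in\mathcal H_2$ and $b_3\in\mathcal H_3$ be non-zero. Condition (C2) holds whenever the span of $\operatorname{supp}\ell$ contains*
$$
e_1=z_1,\qquad e_2=z_2,\qquad e_3=z_3+b_2+b_3 .
$$
*In particular, if $N^1,N^2,N^3$ are independent Poisson processes with arbitrary positive rates, then*
$$
dw+\big(\nu Aw+u(w)\cdot\nabla w\big)\,dt=e_1\,dN^1+e_2\,dN^2+e_3\,dN^3
$$
*has a unique invariant measure and satisfies (1.2), for every $\nu>0$.*

*Proof.* By (5.1), the operators $D_i=B(z_i,\cdot)$, $i=1,2$, vanish on $\mathcal H_1$. On each $\mathcal H_n$ with $n\ge2$, they are non-zero multiples of rotation generators. Two such generators generate $\mathfrak{so}(3)$. Hence the $\mathcal H_n$, $n\ge2$, are irreducible under $D_1,D_2$, and they are pairwise non-isomorphic because their dimensions differ.

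Let $E'$ be the intersection of $E_\infty$ with the algebraic sum $\bigoplus_{n\ge2}\mathcal H_n$. It is invariant under $D_1,D_2$, so it is a sum of some of the $\mathcal H_n$. It contains $D_ie_3=D_ib_2+D_ib_3$, and neither $b_2$ nor $b_3$ is annihilated by both operators. Thus $E'\supset\mathcal H_2\oplus\mathcal H_3$, and also $z_3\in E_\infty$.

For $n\ge3$, the function
$$
B\big(z_3^2-\tfrac13,\ \operatorname{Re}(z_1+iz_2)^n\big)
$$
is a non-zero multiple of $z_3\operatorname{Im}(z_1+iz_2)^n\in\mathcal H_{n+1}$. By induction, $E_\infty$ contains every $\mathcal H_n$, $n\ge1$.

In the displayed equation, $\ell$ has finite support and $h=0$. So (C1) and (C3) hold, and the Main Theorem applies. ∎

Theorem 5.1 also gives (C2) for any law with a density on $\mathcal H_1\oplus\mathcal H_2\oplus\mathcal H_3$. The theory applies equally to a fixed vortex injected at random places.

**Corollary 5.2.** *Let $h=0$, and let $\psi\in H^\infty$ have non-zero components of degrees $1$, $2$ and $3$. If $\eta_k=\psi\circ O_k$, where the $O_k$ are independent uniform rotations, then (1.2) holds for all $\nu,\lambda>0$.*

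*Proof.* The Sobolev norms of the kicks are constant, so (C1) holds. The closure of $E_\infty$ in $H^\infty$ is stable under $B$ and under rotations. It therefore contains $\mathcal H_1\oplus\mathcal H_2\oplus\mathcal H_3$ and, by the preceding proof, all the $\mathcal H_n$. ∎

## Appendix A. Invariant cones

We prove Proposition 2.3. Let $\Lambda=(A+\frac14)^{1/2}-\frac12$, so that $\Lambda=n$ on $\mathcal H_n$ and $A=\Lambda^2+\Lambda$. For an operator $K$, put $K^\alpha=e^{i\alpha\Lambda}Ke^{-i\alpha\Lambda}$. Let $K_j$ be the $j$-th Fourier coefficient of this $2\pi$-periodic family. It is the part of $K$ that maps each $\mathcal H_n$ to $\mathcal H_{n+j}$.

Write $V(t)=u(t)\cdot\nabla$, which is antisymmetric. The operator $\Lambda$ is self-adjoint, elliptic and pseudodifferential of order one. By Egorov's theorem [Ta81], $V^\alpha$ is a smooth family of scalar pseudodifferential operators of order one. A commutator of two such operators again has order one. Consequently, for some $r$,
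$$
\|\partial_\alpha^3V^\alpha(t)v\|\le CM\|v\|_1,\qquad \|[V^\alpha(s),V(t)]v\|\le CM^2\|v\|_1. \tag{A.1}
$$
That only finitely many derivatives of $u$ are needed follows from the uniform boundedness principle, since these expressions are respectively linear and bilinear in the vector fields.

*Step 1: Localisation.* Let $D=N^{1/3}$ and
$$
\Theta=\big(1-|\Lambda-N|/D\big)^+,\qquad \tilde V=\Theta V\Theta .
$$
Extend $\tilde V$ by zero outside $I$. We have $\|V\Theta\|=\|\Theta V\|\le CmN$.

By (A.1) and antisymmetry, for $j\ne0$ the norm of $V_j$ on $\mathcal H_n$ is at most $CM|j|^{-3}(1+\min(n,n+j))$. The values of $\Theta$ at $n$ and $n+j$ differ by at most $|j|/D$, and both vanish unless $\min(n,n+j)\le2N$. Summing over $j$ gives $\|[\Theta,V]\|\le CMN/D$.

Expanding the commutators and using (A.1), we obtain
$$
\|[\tilde V^\alpha(s),K]\|\le CM^2N^2/D\qquad\text{for }K=V(t),\ \tilde V(t),\ \tilde V_0(t). \tag{A.2}
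$$
For $\tilde V_0$, we have used that it is the average of the operators $\tilde V^{\alpha}$.

*Step 2: The change of variables.* Define the real finite-rank operator $\chi=\sum_{j\ne0}\chi_j$ by
$$
\chi_j(t)=\int_{-\infty}^te^{-2\nu Nj(t-s)}\tilde V_j(s)\,ds\quad(j>0),\qquad
\chi_j(t)=-\int_t^\infty e^{-2\nu Nj(t-s)}\tilde V_j(s)\,ds\quad(j<0).
$$
It is Lipschitz in $t$, acts only between degrees $n$ with $|n-N|<D$, and solves
$$
\dot\chi+2\nu N[\Lambda,\chi]=\tilde V-\tilde V_0. \tag{A.3}
$$
Summing the geometric series in $j$, we find
$$
\chi(t)=\int_{\mathbf R}\int_{-\pi}^\pi g\big(2\nu N(t-s),\alpha\big)\,\tilde V^\alpha(s)\,d\alpha\,ds,\qquad |g(\sigma,\alpha)|=\frac1{2\pi|e^{|\sigma|+i\alpha}-1|}.
$$
The kernel $g$ is integrable. Hence, by (A.2),
$$
\|\chi\|\le Cm,\qquad\|[\chi,K]\|\le CM^2N/D\quad\text{for }K=V,\ \tilde V,\ \tilde V_0. \tag{A.4}
$$
Also, $A-2N\Lambda$ differs from $(\Lambda-N)^2+(\Lambda-N)$ by a constant, so $\|[A-2N\Lambda,\chi]\|\le CmD^2$.

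Set $G=e^\chi$ and $y=Gv$. Then
$$
\dot y=-\nu Ay+\int_0^1e^{s\chi}\big(\dot\chi+\nu[A,\chi]\big)e^{-s\chi}y\,ds-e^\chi(V+W)e^{-\chi}y .
$$
For $0\le s\le1$, we have $\|e^{s\chi}Ke^{-s\chi}-K\|\le e^{2\|\chi\|}\|[\chi,K]\|$. So (A.3) and (A.4) give
$$
\dot y=-\nu Ay-\tilde V_0y-(V-\tilde V)y+\mathcal Ey,\qquad\|\mathcal E\|\le CM^2e^{Cm}N^{2/3}. \tag{A.5}
$$
The remaining large term $\tilde V_0$ is antisymmetric and commutes with $\mathsf P_N$.

*Step 3: The errors are smaller than the gap.* Let $y_n$ be the component of $y$ in $\mathcal H_n$, and put
$$
|y|_*^2=\sum_n\sigma_n\|y_n\|^2,\qquad\sigma_n=|n(n+1)-(N+1)^2|\ge\max(n,N)\max(1,|n-N|).
$$
Then
$$
\|y\|^2\le N^{-1}|y|_*^2,\qquad\|\nabla y\|^2\le CN|y|_*^2,\qquad\|(1-\Theta)y\|^2\le(ND)^{-1}|y|_*^2 .
$$
Since $V-\tilde V=(1-\Theta)V+\Theta V(1-\Theta)$, it follows that
$$
|\langle(\mathcal E-V+\tilde V)y,y'\rangle|\le CM^2e^{Cm}N^{-1/6}|y|_*|y'|_*\le\tfrac14\nu\delta^2|y|_*|y'|_*,
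$$
provided that $C_0$ is large.

*Step 4: The cones.* Put $p=\mathsf P_Ny$, $q=\mathsf Q_Ny$ and $\kappa=\nu(N+1)^2$. By (A.5),
$$
\begin{aligned}
\tfrac12\tfrac d{dt}\|p\|^2+\kappa\|p\|^2&\ge\nu|p|_*^2-\tfrac14\nu\delta^2|y|_*^2,\\
\tfrac12\tfrac d{dt}\|q\|^2+\kappa\|q\|^2&\le-\nu|q|_*^2+\tfrac14\nu\delta^2|y|_*^2 .
\end{aligned}
$$
Thus $e^{2\kappa t}(\|p\|^2-\|q\|^2)$ is non-decreasing, and strictly increasing while $y\ne0$. This proves the assertion about $\mathcal C_1$.

While the ratio $\|q\|/\|p\|$ lies in $[\delta,1]$, the same inequalities give
$$
\frac d{dt}\log\frac{\|q\|}{\|p\|}\le-\frac\nu2\Big(\frac{|p|_*^2}{\|p\|^2}+\frac{|q|_*^2}{\|q\|^2}\Big)\le-\nu N .
$$
For large $C_0$, the hypothesis on $N$ implies $\nu N\ge\log(1/\delta)$. So the ratio is at most $\delta$ after one unit of time, and remains so. ∎

## Appendix B. Pathwise estimates

We prove Lemma 2.1. Between jumps, $\frac d{dt}\|w\|\le-2\nu\|w\|+\|h\|$, which gives (i).

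Work on $[t-1,t]$ and write $\rho=\rho_t$. Then $\|w\|\le C\rho$, and a jump increases $\|w\|^2$ by at most $C\rho|\eta_j|$. The enstrophy balance yields
$$
\int_{t-1}^t\|w\|_1^2\le C\rho^2. \tag{B.1}
$$
In particular, $\|w\|_{L^4}\le C\rho$ at some time in this interval. Transport and diffusion do not increase the $L^4$ norm, so $\|u(w_t)\|_{L^\infty}\le C\|w_t\|_{L^4}\le C\rho$.

For $s=s_0$, the Leibniz rule, the embedding $H^{1/2}\subset L^4$ and interpolation give $\|u(w)w\|_s\le C\|w\|\,\|w\|_{s+1/2}$. Therefore, between jumps and for some $p'$,
$$
\tfrac d{dt}\|w\|_s^2+c\|w\|_{s+1}^2\le C\rho^{p'},\qquad \|w\|_{s+1}^2\ge c\rho^{-2/s}\|w\|_s^{2+2/s}.
$$
The jumps add at most $\rho$ in total to $\|w\|_s$. The superlinear damping thus gives $\|w_t\|_s\le C\rho^p$, independently of the regularity of $w_{t-1}$. This proves (ii).

The difference $v=w-w'$ has no jumps and solves
$$
\partial_tv+\nu Av+u(w')\cdot\nabla v+u(v)\cdot\nabla w=0 .
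$$
Since $\|u(v)\|_{L^4}\le C\|v\|_{L^{4/3}}$, we have
$$
\tfrac d{dt}\|v\|_{L^{4/3}}\le C\|w\|_1\|v\|_{L^{4/3}},\qquad \tfrac d{dt}\|v\|^2\le C\|w\|_1^2\|v\|_{L^{4/3}}^2 .
$$
By (B.1), the first inequality gives $\|v\|_{L^{4/3}}\le e^{C\rho}\|v_{t-1}\|$, and the second then gives (iii). The same computation applies to (2.1). ∎

## References

[AS08] A. Agrachev, A. Sarychev. Solid controllability in fluid dynamics. In *Instability in Models Connected with Fluid Flows I*, Springer, 2008.

[BH12] Y. Bakhtin, T. Hurth. Invariant densities for dynamical systems with random switching. *Nonlinearity* 25 (2012).

[CP90] E. Carlen, É. Pardoux. Differential calculus and integration by parts on Poisson space. In *Stochastics, Algebra and Analysis in Classical and Quantum Dynamics*, Kluwer, 1990.

[HM06] M. Hairer, J. Mattingly. Ergodicity of the 2D Navier–Stokes equations with degenerate stochastic forcing. *Ann. of Math.* 164 (2006).

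[HM08] M. Hairer, J. Mattingly. Spectral gaps in Wasserstein distances and the 2D stochastic Navier–Stokes equations. *Ann. Probab.* 36 (2008).

[HM11] M. Hairer, J. Mattingly. A theory of hypoellipticity and unique ergodicity for semilinear stochastic PDEs. *Electron. J. Probab.* 16 (2011).

[HMS11] M. Hairer, J. Mattingly, M. Scheutzow. Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. *Probab. Theory Related Fields* 149 (2011).

[Il91] A. Il'in. The Navier–Stokes and Euler equations on two-dimensional closed manifolds. *Math. USSR-Sb.* 69 (1991).

[KNS20] S. Kuksin, V. Nersesyan, A. Shirikyan. Exponential mixing for a class of dissipative PDEs with bounded degenerate noise. *Geom. Funct. Anal.* 30 (2020).

[KS12] S. Kuksin, A. Shirikyan. *Mathematics of Two-Dimensional Turbulence*. Cambridge University Press, 2012.

[KZ18] A. Kostianko, S. Zelik. Inertial manifolds for 1D reaction-diffusion-advection systems. Part II: periodic boundary conditions. *Commun. Pure Appl. Anal.* 17 (2018).

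[KZ20] S. Kuksin, H. Zhang. Exponential mixing for dissipative PDEs with bounded non-degenerate noise. *Stochastic Process. Appl.* 130 (2020).

[LLL26] Z. Lian, R. Liu, K. Lu. Unique ergodicity for the projective process of the 2D Navier–Stokes equation with nondegenerate noise. arXiv:2608.18075.

[LXZ26] Z. Liu, S. Xiang, Z. Zhang. Exponential mixing for the stochastic Navier–Stokes equation with localized noise. arXiv:2608.28964.

[MS88] J. Mallet-Paret, G. Sell. Inertial manifolds for reaction diffusion equations in higher space dimensions. *J. Amer. Math. Soc.* 1 (1988).

[Ne08] V. Nersesyan. Polynomial mixing for the complex Ginzburg–Landau equation perturbed by a random force at random times. *J. Evol. Equ.* 8 (2008).

[NR21] V. Nersesyan, R. Raquépas. Exponential mixing under controllability conditions for SDEs driven by a degenerate Poisson noise. *Stochastic Process. Appl.* 138 (2021); arXiv:1903.08089.

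[PZZ24] X. Peng, J. Zhai, T. Zhang. Ergodicity for 2D Navier–Stokes equations with a degenerate pure jump noise. arXiv:2405.00414.

[Ta81] M. Taylor. *Pseudodifferential Operators*. Princeton University Press, 1981.

[Vi09] C. Villani. *Optimal Transport: Old and New*. Springer, 2009.

[We77] A. Weinstein. Asymptotics of eigenvalue clusters for the Laplacian plus a potential. *Duke Math. J.* 44 (1977).
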